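# Hadwiger's conjecture holds for $K_r$-free graphs of large chromatic number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r\ge3$, we prove that the maximum chromatic number of a $K_r$-free graph with no $K_{h+1}$ minor is $(1-2^{2-r}+o(1))h$. In particular, Hadwiger's conjecture holds for triangle-free graphs, and for graphs excluding any fixed subgraph, once the chromatic number is large. More precisely, it holds whenever $\omega\le c\sqrt{\log\chi}$, while it has counterexamples with $\omega\le\log\chi+O(1)$. We also determine exactly the maximum chromatic number of a $K_r$-free graph of given treewidth, and prove Hadwiger's conjecture for all $\ell$-link graphs with $\ell\ge1$.

## 1. Introduction

Graphs are finite, and simple except in Section 6. We write $\log$ for $\log_2$, and $\operatorname{had}(G)$ for the order of a largest clique minor of $G$.

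Hadwiger conjectured that $\chi(G)\le\operatorname{had}(G)$. This was recently disproved [14], by graphs of independence number two. The bound $\chi(G)=O(\operatorname{had}(G))$ does hold [13], and the best announced constant is 30 [15]. It remains to understand which graphs satisfy the original inequality.

Jia and Wood [9] proved the inequality for many $\ell$-link graphs. For $\ell\ge2$ these graphs have bipartite neighbourhoods, so they are $K_4$-free. We show that, for large chromatic number, excluding a fixed clique is already enough.

### Previous results

Let $f_r(h)$ be the maximum chromatic number of a $K_r$-free graph $G$ with $\operatorname{had}(G)\le h$.

* Kühn and Osthus [12] proved Hadwiger's conjecture for graphs of large chromatic number that exclude a fixed *bipartite* subgraph.
* Dvořák and Yepremyan [5], for $r=3$, and Bucić, Fox and Sudakov [2], for all fixed $r$, proved the independence-number version for $K_r$-free graphs, with a polynomial gain.
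* Delcourt and Postle [3] proved $f_r(h)=O(h)$ for fixed $r$, with a large constant.
* Bradač, Fox, Steiner, Sudakov and Zhang [1] record the triangle-free case of Hadwiger's conjecture as open. They prove it for large $h$ when the maximum degree is at most $\exp(h^{1-\varepsilon})$.
* Dvořák and Kawarabayashi [4, Theorem 2] constructed $K_r$-free graphs of treewidth at most $t$ and chromatic number at least
$$g(t,r)=\min\left\{t+1,\ t+2-\left\lfloor\frac{t+1}{2^{r-2}}\right\rfloor\right\}.$$
(This is the closed form of their recurrence.) They proved that this is optimal for $r=3$, and asked for the optimum when $r\ge4$ [4, Problem 3].

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for all integers $r\ge3$ and $h\ge2^{Cr^2}$,
$$(1-2^{2-r})h\ \le\ f_r(h)\ \le\ (1-2^{2-r})h+h^{1-1/(100r)}\ <\ h.$$

The lower bound comes from [4], and the upper bound is new. For example, triangle-free graphs with no $K_{h+1}$ minor are $(\frac12+o(1))h$-colourable, and $\frac12$ is best possible. The theorem makes no claim for small $h$.

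**Corollary 2.**

(a) There is $c>0$ such that Hadwiger's conjecture holds for every graph with $\omega\le c\sqrt{\log\chi}$.

(b) There are counterexamples of arbitrarily large chromatic number with $\omega\le\log\chi+O(1)$.

Our method also solves the problem of Dvořák and Kawarabayashi.

**Theorem 3.** For $t\ge0$ and $r\ge3$, the maximum chromatic number of a $K_r$-free graph of treewidth at most $t$ is exactly $g(t,r)$.

A separate short argument settles the cases left open in [9].

**Theorem 4.** Hadwiger's conjecture holds for the $\ell$-link graph of every loopless multigraph, for every $\ell\ge1$.

### Outline

Section 2 partitions a graph with no $K_{h+1}$ minor into blocks, arranged in a forest. When the blocks are coloured from the top down, each uncoloured component has its neighbours in two blocks and at most $h-1$ further vertices. This step uses the polynomial graph minor structure theorem [8], as does [1].

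Section 3 gives an optimal on-line colouring rule for $K_r$-free graphs, in a form that can colour a whole independent set using few colours. The on-line viewpoint is from [4]. Section 4 shows that each block is a union of few independent sets. Section 5 combines these ingredients.

## 2. A decomposition theorem

For a vertex set $R$, let $N(R)$ be the set of vertices outside $R$ that have a neighbour in $R$. A node of a rooted forest counts as its own ancestor and descendant.

**Theorem 5.** There is an absolute constant $A$ with the following property. Let $h\ge4$ and $\operatorname{had}(G)\le h$. Then $V(G)$ has a partition into *blocks* $B_x$, indexed by the nodes of a rooted forest, such that the following hold. Here $R_x$ is the union of the blocks of the descendants of $x$.

* **(D1)** The sets $R_x$ of the roots are the components of $G$. The sets $R_y$ of the children $y$ of $x$ are the components of $G[R_x\setminus B_x]$.
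* **(D2)** Each block is partitioned into a set of at most $h^A$ vertices and seven possibly empty independent sets, called *thin sets*.
* **(D3)** For each $x$, there are at most two blocks, belonging to proper ancestors of $x$, whose union contains all but at most $h-1$ vertices of $N(R_x)$. This union also contains every thin set with two or more vertices in $N(R_x)$.

We use the following theorem of Gorsky, Seweryn and Wiederrecht [8, Theorem 1.1].

> Every graph with no $K_{h+1}$ minor is obtained by clique-sums from graphs of the following form: a graph embedded in a surface of Euler genus $O(h^2)$, with $h^{O(1)}$ vortices of width $h^{O(1)}$ and $h^{O(1)}$ apex vertices added.

As usual, a vortex is attached along the boundary of a face. It has a path-decomposition indexed by the boundary vertices in cyclic order, with each boundary vertex in its own bag.

**Lemma 6.** Let $G$ be as in Theorem 5. For some $w=h^{O(1)}$, there are a rooted tree-decomposition $(T,(V_z))$ of $G$, a partition of $T$ into subtrees called *zones*, and a set $P_Y\subseteq V(G)$ for each zone $Y$, such that:

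1. For $z\in Y$, we have $P_Y\subseteq V_z$, and $W_z:=V_z\setminus P_Y$ has at most $w$ vertices.
2. Vertices of $P_Y$ occur only in bags of descendants of $\operatorname{top}(Y)$, the highest node of $Y$.
3. $G[P_Y]$ has a proper colouring $\psi_Y:P_Y\to[7]$ that is injective on $P_Y\cap V_z$ for every $z\notin Y$.

*Proof.* We first show that each summand $H$ in the structure theorem has a set $P$ with $\chi(H[P])\le7$ and $\operatorname{tw}(H-P)=h^{O(1)}$.

Take the embedded graph induced on the boundary vertices of the vortices. Join consecutive boundary vertices, and put in each vortex face a new vertex adjacent to its boundary. The new vertices dominate this graph, so its components have diameter $h^{O(1)}$. A graph of Euler genus $\gamma$ and diameter $d$ has treewidth $O((\gamma+1)d)$ [7]. So this graph has a tree-decomposition of width $h^{O(1)}$. Replace each boundary vertex by its vortex bag, and add the apex vertices to all bags. This shows that the vortex and apex vertices induce a subgraph of $H$ of treewidth $h^{O(1)}$.

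The other vertices induce an embedded graph. Repeatedly remove from it a vertex of degree at most six, and let $P$ be the set of removed vertices. Then $H[P]$ is 7-colourable, and by Euler's formula only $O(h^2)$ vertices are left. So $P$ is as required.

This property passes to subgraphs. Hence $G$ has a tree-decomposition in which every torso $H$ has such a set $P$. Adhesion sets are cliques in the torsos, so they have size $h^{O(1)}$. Root this decomposition.

For a torso $H$, let $X$ be its adhesion set with its parent, with $X=\emptyset$ at the root. Take a rooted tree-decomposition of $H-P$ of width $h^{O(1)}$, and add $P\cup X$ to every bag. Its tree is a zone $Y$, and we put $P_Y=P\setminus X$. Attach its root to a node of the parent zone whose bag contains the clique $X$.

Properties 1 and 2 follow. For property 3, restrict a proper 7-colouring of $H[P]$. If $z\notin Y$, then $P_Y\cap V_z$ lies in an adhesion set, which is a clique of $H$. ∎

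The sets $P_Y$ are pairwise disjoint, by properties 1 and 2. We will repeatedly use the following consequence.

**(∗)** If $u\in P_Y\cap V_z$, and $Y'\ne Y$ is a zone whose top lies on the path from $z$ to $\operatorname{top}(Y)$, then $u\in W_{\operatorname{top}(Y')}$.

The next lemma is a standard contraction argument; compare [6].

**Lemma 7.** Let $\operatorname{had}(G)\le h$ and $S\subseteq V(G)$. Then $G-S$ contains at most $\binom{|S|}2$ disjoint connected sets that each have at least $h$ neighbours in $S$.

*Proof.* Process the sets in turn, building a minor on vertex set $S$. The neighbours in $S$ of the next set cannot form a clique in the current minor, as this would give a $K_{h+1}$ minor. Contract the set into one of two nonadjacent neighbours. Each step adds an edge on $S$. ∎

*Proof of Theorem 5.* Fix the decomposition from Lemma 6. For a connected set $R$, the nodes whose bags meet $R$ form a subtree of $T$. Let $z(R)$ be its highest node, and let $Y(R)$ be the zone of $z(R)$.

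We choose the blocks recursively, following (D1). For each set $R$ that we reach, we maintain a partition $N(R)=S\cup P$ such that:

* **(I1)** $|S|\le h+3w$.
* **(I2)** If $P\ne\emptyset$, then $P$ lies in a single earlier block, $P\subseteq P_{Y(R)}$, and $R\cap P_{Y(R)}=\emptyset$.
* **(I3)** If a thin set $J$ has $|J\cap N(R)|\ge2$, then $J\cap N(R)\subseteq P$.

For a component of $G$, take $S=P=\emptyset$.

*Choosing the block.* Consider the connected subsets of $R$ with at least $h$ neighbours in $S$. For any family of subtrees of a tree, the maximum number of disjoint members equals the minimum number of nodes meeting all members. So by Lemma 7, there are at most $\binom{|S|}2$ nodes whose bags together meet all these subsets.

Add $z(R)$ to these nodes, close under lowest common ancestors, and then add the top of the zone of each chosen node. Call the result $Z$. Then $|Z|\le4(|S|^2+1)$. The last step adds only ancestors of chosen nodes, so $Z$ is still closed under lowest common ancestors. Define the nonempty block
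$$B=R\cap\bigcup_{z\in Z}V_z.$$

The set $B^0=R\cap\bigcup_{z\in Z}W_z$ has at most $h^A$ vertices, for a suitable constant $A$. Every vertex of $B\setminus B^0$ lies in some $P_Y$ with $\operatorname{top}(Y)\in Z$. Divide these vertices into seven thin sets according to their colours under the maps $\psi_Y$.

The thin sets are independent. Indeed, suppose that adjacent vertices of $B\setminus B^0$ lie in $P_{Y_1}$ and $P_{Y_2}$, with $Y_1\ne Y_2$. Both tops are ancestors of a node whose bag contains the two vertices. So (∗) puts one of the vertices in $B^0$, a contradiction. This proves (D2).

*Passing to a component.* Let $R'$ be a component of $G[R\setminus B]$, and put $Y'=Y(R')$. By the choice of $B$,
$$N(R')\subseteq S\cup P\cup B,\qquad |N(R')\cap S|\le h-1.\tag{1}$$
The nodes whose bags meet $R'$ lie in one component $K$ of $T-Z$. Since $Z$ is closed under lowest common ancestors, $K$ has at most two neighbours in $Z$. We claim that
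$$\operatorname{top}(Y)\in Z\ \text{ and }\ Y\ne Y'\quad\Longrightarrow\quad N(R')\cap P_Y\subseteq W_{\operatorname{top}(Y')}.\tag{2}$$
Let $u\in N(R')\cap P_Y$, and let $V_z$ contain $u$ and a vertex of $R'$. The path from $z$ up to $z(R')$ lies in $K$, and its continuation to $\operatorname{top}(Y')$ lies in $Y'$. Neither part contains $\operatorname{top}(Y)$, which is an ancestor of $z$. So (∗) gives (2).

If $\operatorname{top}(Y')\in Z$, put $P'=N(R')\cap P_{Y'}\cap(P\cup B)$. Otherwise put $P'=\emptyset$. Let $S'=N(R')\setminus P'$. We verify the invariants for $R'$.

(I1): Let $u\in S'\setminus S$, so that $u\in P\cup B$. If $u\in B$, then $u\in V_z$ for a neighbour $z\in Z$ of $K$. If $u\in P$, then $u\in P_{Y(R)}$. Thus either $u$ lies in one of at most two sets $W_z$, or $u\in P_Y$ for a zone $Y$ with $\operatorname{top}(Y)\in Z$. In the latter case $Y\ne Y'$, because $u\notin P'$, and (2) applies. With (1), this gives $|S'|\le h-1+3w$.

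(I2): Suppose $P'\ne\emptyset$. Then $\operatorname{top}(Y')\in Z$, so $R'\cap P_{Y'}=\emptyset$. If $P'$ meets $P$, then $Y'=Y(R)$ and $R\cap P_{Y'}=\emptyset$, so $P'\subseteq P$. Otherwise $P'\subseteq B$.

(I3): Let $J$ be thin, and suppose $J'=J\cap N(R')$ has at least two vertices. We first show that $J'\subseteq P_Y\cap(P\cup B)$ for a single zone $Y$ with $\operatorname{top}(Y)\in Z$. If $J$ belongs to an earlier block, this follows from (I2) and (I3) for $R$. If $J\subseteq B$, then the top of each zone $Y$ with $P_Y\cap J'\ne\emptyset$ lies in $Z$ and is an ancestor of every node of $K$. Two such zones would put a vertex of $J'$ in $B^0$, by (∗).

Now $\psi_Y$ is constant on $J'$. By (2) and Lemma 6(3), this forces $Y=Y'$. Hence $J'\subseteq P'$.

Finally, (D3) holds for $R'$ by (1) and (I3), using $B$ and the block containing $P$. ∎

## 3. The colouring rule

Throughout this section, $G$ is $K_r$-free with $r\ge3$, and the colour set is $[k]$. The vertices are partitioned into independent sets called *classes*, some of which are declared *thin*.

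Let $U\subseteq V(G)$ be properly coloured. A vertex outside $U$ *misses* a colour if it has no neighbour of that colour in $U$.

### Certificates

A *certificate* on $U$ consists of two partitions.

* The set $U$ is partitioned into *tokens*. Each token is a nonempty monochromatic subset of a class. Two distinct tokens are *rivals* if they lie in the same thin class.
* The tokens are partitioned into nonempty *groups*. Any two tokens in a group are either rivals or complete to each other in $G$.

A token has *weight* 1 if it is a single vertex and has no rival. Otherwise it has weight 2. For Theorem 3, all tokens will be single vertices without rivals, so a certificate will just be a partition of $U$ into cliques.

An *$i$-selection* is a set of tokens that have distinct colours, include no two rivals, and include at most $i$ tokens from each group. Let $\rho_i$ be the maximum size of an $i$-selection, so $\rho_0=0$. Restricting a certificate to a subset of $U$ does not increase any $\rho_i$.

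Our aim is to keep $\rho_1,\dots,\rho_{r-2}$ small. Lemma 8 shows that a small $\rho_{r-2}$ leaves a colour available for every new vertex. Lemmas 9 and 10 show that once $\rho_i$ is large, we can stop it from growing.

Let $\Gamma$ be the bipartite multigraph whose vertices are the $k$ colours and the groups. Each token is an edge of $\Gamma$, joining its colour to its group. For a component $C$ of $\Gamma$, let $d(C)$ and $g(C)$ be its numbers of colours and groups.

Call a set $D$ of colours *available* if every vertex outside $U$ misses some colour in $D$.

**Lemma 8.** Suppose at most $b$ tokens have rivals, and $k-\rho_{r-2}-b\ge m>0$. Then there is an available set of at most $k/m$ colours.

*Proof.* Delete from $\Gamma$ all tokens with rivals, and all groups that become empty. The remaining tokens in a group are pairwise complete, so there are at most $r-1$ of them.

In each component of the resulting graph, root a spanning tree at a colour. For every other colour, select the edge to its parent. The edge from a group to its own parent is not selected. So this is an $(r-2)$-selection covering all but one colour of the component.

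Selections in different components can be combined. Hence at least $k-\rho_{r-2}$ components have no $(r-2)$-selection covering all their colours. At least $m$ of these contain no colour of a deleted token. One of them has a colour set $D$ of size at most $k/m$.

Suppose $v\notin U$ has a neighbour in $U$ of each colour in $D$. Choose one for each colour, and take the tokens containing them. If $r-1$ of these tokens were in one group, then $v$ would lie in a $K_r$. So they form an $(r-2)$-selection covering $D$, a contradiction. ∎

A component $C$ of $\Gamma$ is *$i$-critical* if:

* it is a tree and all its tokens have weight 1;
* $d(C)=i\,g(C)$; and
* some $i$-selection covers all its colours.

**Lemma 9.** Let $i\ge1$. If the total weight is at most $W$, there are at least $2\rho_i-\rho_{i-1}-W$ components that are $i$-critical.

*Proof.* Take a maximum $i$-selection. Call a group *full* if it has $i$ selected tokens. Dropping one token from each full group gives an $(i-1)$-selection, so at least $\rho_i-\rho_{i-1}$ groups are full.

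Suppose a component $C$ has $\sigma$ selected tokens, $f$ full groups and weight $W_C$. Then $\sigma\le d(C)$ and $f\le g(C)$. Connectivity gives $W_C\ge d(C)+g(C)-1$. Therefore the integer $\sigma+f-W_C$ is at most 1, and it equals 1 only if $C$ is $i$-critical. Sum over the components. ∎

An $i$-critical component $C$ has two properties.

* **(C1)** Every vertex $v\notin U$ misses a colour of $C$ or is complete to a group of $C$.
* **(C2)** For $j\le i$, $C$ contains a $j$-selection of size $j\,g(C)$. For $j\ge i$, it contains one of size $d(C)$.

For (C1), exactly $d(C)+g(C)-1$ vertices of $U$ have colours in $C$. If $v$ has a non-neighbour in each group, it has at most $d(C)-1$ neighbours among them. For (C2), an $i$-selection covering the colours of $C$ uses exactly $i$ tokens from each group of $C$.

**Lemma 10.** Let $U$ have a certificate, and let $J$ be a nonempty class disjoint from $U$. Let $I\subseteq[r-2]$ and $L\ge1$. Suppose there is an available set $D$ with $|D|\le L$, and that one of the following holds.

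(a) $J$ is thin, and for each $i\in I$ there is an $i$-critical component with at most $L$ colours.

(b) $M\ge16L^2\ln(2|J|)$ is an integer, and for each $i\in I$ there are at least $8M$ components that are $i$-critical and have at most $L$ colours.

Then the proper colouring and the certificate extend to $U\cup J$ without increasing $\rho_i$ for any $i\in I$. The old tokens are unchanged. There are at most $rL^2$ new tokens in case (a), and at most $rM$ in case (b).

*Proof.* Write $I=\{i_1>\dots>i_s\}$. For $0\le j\le s$, an *option of depth $j$* consists of the following.

* A colour. If $j=0$, it belongs to $D$. Otherwise it belongs to an $i_j$-critical component, called the *donor*.
* If $j<s$, a group. It belongs to an $i_{j+1}$-critical component, called the *host*.

An option *suits* $v\in J$ if $v$ misses its colour and is complete to its group, when it has one. We construct a short list of options such that every $v\in J$ is suited by one of them.

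*Case (a).* Fix an $i_j$-critical component $C_j$ with at most $L$ colours for each $j\in[s]$. List all options that use only $D$ and these components. Since $g(C_j)\le d(C_j)\le L$, there are at most $rL^2$ options.

Given $v$, take the least $j\ge0$ such that $j=s$ or $v$ is complete to a group of $C_{j+1}$. If $j=0$, then $v$ misses a colour of $D$. Otherwise it misses a colour of $C_j$, by (C1). So some listed option of depth $j$ suits $v$.

*Case (b).* For each $j\in[s]$, fix a pool $\mathcal C_j$ of $8M$ components that are $i_j$-critical and have at most $L$ colours. The pools are disjoint, since the ratio $d(C)/g(C)$ determines $j$.

For each depth, draw $M$ options one after another. Draw donors and hosts uniformly from the members of the relevant pools not yet drawn in either role. Then choose the colour and the group uniformly. Each pool loses at most $2M$ members in total.

Given $v$, take the least $j\ge0$ such that $j=s$ or at least half the members of $\mathcal C_{j+1}$ have a group complete to $v$. If $j\ge1$, then by (C1), $v$ misses a colour in at least half the members of $\mathcal C_j$. Conditional on all earlier draws, each option of depth $j$ therefore suits $v$ with probability at least $1/(4L)^2$. The probability that none suits $v$ is at most
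$$e^{-M/(16L^2)}\le\frac1{2|J|}.$$
So some list of at most $rM$ options works for all $v\in J$. In this list the hosts are distinct, and no host is also a donor.

*The extension.* Assign each $v\in J$ to a listed option that suits it, and give it the colour of that option. This colouring is proper. The vertices assigned to one option, if there are any, form a new token. Add this token to the option's group, or make it a new group if the option has depth $s$. Two new tokens can join the same group only in case (a), where they are rivals. So we obtain a certificate.

Fix $i=i_e\in I$, and let $S$ be an $i$-selection of the new certificate. Define two sets of components of the old graph $\Gamma$:

* $\mathcal H$ consists of the hosts of the new tokens in $S$ of depth less than $e$;
* $\mathcal D$ consists of the donors of the new tokens in $S$ of depth at least $e$.

These sets are disjoint. In case (a), this is because $S$ has at most one new token. In case (b), it holds by construction.

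Remove from $S$ all new tokens, and all old tokens in members of $\mathcal H\cup\mathcal D$. Every removed token lies in a group of a member of $\mathcal H$, or has a colour of a member of $\mathcal D$. So the number removed is at most
$$\sum_{C\in\mathcal H}i\,g(C)+\sum_{C\in\mathcal D}d(C).\tag{3}$$
Each member of $\mathcal H$ is $i'$-critical for some $i'\ge i$, and each member of $\mathcal D$ for some $i'\le i$. By (C2), these components contain old $i$-selections of total size (3). Insert these selections.

Different components share no colours or groups, and the inserted tokens have no rivals. The result is therefore an old $i$-selection of size at least $|S|$. So $\rho_i$ has not increased. ∎

*Proof of Theorem 3.* The lower bound is [4, Theorem 2], and $\chi\le t+1$ is standard. Put
$$n=t+1,\qquad a_i=n-\lfloor n/2^i\rfloor,\qquad k=a_{r-2}+1.$$
It suffices to find a $k$-colouring. Note that $a_0=0$ and $2a_i-a_{i-1}\ge n$.

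Make each vertex its own thin class. Process a rooted tree-decomposition of width at most $t$ from the top down. On entering a bag, restrict its parent's certificate to their intersection. Then add the remaining vertices of the bag one at a time. We maintain $\rho_i\le a_i$ for all $i\in[r-2]$.

Just before a vertex is added, $U$ contains all its coloured neighbours. The total weight is $|U|\le t$, and there are no rivals. Lemma 8 gives an available set. For each $i$ in $I=\{i\in[r-2]:\rho_i=a_i\}$, Lemma 9 gives at least $n-t=1$ component that is $i$-critical.

Apply Lemma 10(a) with $L=k$. It does not increase $\rho_i$ for $i\in I$. It adds one token, so every other $\rho_i$ increases by at most one. The invariant is preserved. ∎

## 4. Graphs of polynomial order

For fixed $r$, a bound of the following kind follows from [2]. We give a proof that is uniform in $r$. The idea that graphs without sparse cuts have large minors appears in [11].

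**Lemma 11.** For every $A$ there is $C$ such that the following holds for $r\ge3$ and $h\ge2^{Cr^2}$. Every $K_r$-free graph $G$ with $\operatorname{had}(G)\le h$ and at most $h^A$ vertices satisfies $\chi(G)\le h^{1-1/(20r)}$.

*Proof.* Implicit constants depend only on $A$. Put $\lambda=\log h$ and $\varphi=h^{-1/(12r)}$. By the Kostochka–Thomason theorem [10], there is $\Delta$ with $h\le\Delta=O(h\sqrt\lambda)$ such that every minor of $G$ has average degree at most $\Delta/2$.

**Claim.** There is $N=O(\Delta\lambda^2\varphi^{-11})$ with the following property. Every subgraph $H=(V,E)$ of $G$ with maximum degree at most $\Delta$ and $n>N$ vertices has a set $S$ with $0<|S|\le n/2$ and $e(S,V\setminus S)<\varphi\Delta|S|$.

Suppose $H$ has no such set. In particular, its minimum degree is at least $\varphi\Delta$.

*Step 1: small deletions leave a large set of small diameter.* Let $U\subseteq V$ with $|U|\le\varphi n/12$. Choose a maximal $Z\subseteq V\setminus U$ such that $|Z|\le n/2$ and $e(Z,W)\le\varphi\Delta|Z|/2$, where $W=V\setminus(U\cup Z)$. Then
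$$\varphi\Delta|Z|\le\Delta|U|+\varphi\Delta|Z|/2.$$
Hence $|Z|\le2|U|/\varphi\le n/6$. It follows that $e(Z,W)\le\Delta|U|$ and $|V\setminus W|\le3|U|/\varphi$.

Every nonempty $S\subseteq W$ with $|S|\le|W|/2$ satisfies $e(S,W\setminus S)\ge\varphi\Delta|S|/2$. If $|S\cup Z|\le n/2$, this follows from maximality. Otherwise $|S|>n/3$, and
$$e(S,W\setminus S)\ge\varphi\Delta|S|-2\Delta|U|\ge\varphi\Delta|S|/2.$$
So balls in $H[W]$ grow by a factor of at least $1+\varphi/2$ until they contain more than half of $W$. Thus $H[W]$ has diameter less than some $\tau=\Theta(\lambda/\varphi)$, independent of $H$ and $U$.

*Step 2: a dense minor.* Set
$$\beta=\frac{\varphi^2}{128},\qquad m=\lceil1536\,\tau\varphi^{-4}\rceil,\qquad N=\frac{4m^2\Delta}{\varphi},$$
$$M=\left\lfloor\frac{\beta\varphi n}{3m\tau}\right\rfloor,\qquad \mu=\frac{(M-1)m\Delta}{n}.$$
Since $n>N$ and $h$ is large, we have $M\ge4$ and $\mu\ge\varphi^3\Delta/(768\tau)\ge1$.

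Choose independent uniform vertices $x_{ia}\in V$ for $i\in[M]$ and $a\in[m]$. We construct disjoint sets $A_1,\dots,A_M$ in turn, each connected or empty and of size at most $m\tau$. At stage $i$, apply Step 1 to $U=\bigcup_{j<i}A_j$, choosing $W$ as a function of $U$ alone. Then $|V\setminus W|\le\beta n$. Call $(i,a)$ *lost* if $x_{ia}\notin W$. Join the other vertices $x_{ia}$ by short paths in $H[W]$ to form $A_i$. Each index is lost with probability at most $\beta$.

Form an auxiliary graph on the indices, joining $(i,a)$ to $(j,b)$ when $i\ne j$ and $x_{ia}x_{jb}\in E$. We have three estimates.

* Its expected number of edges is at least $Mm\mu\varphi/2$.
* Given $x_{ia}$, the degree of $(i,a)$ is binomial with mean at most $\mu$. Its second moment is therefore at most $2\mu^2$. By Cauchy–Schwarz, the expected number of edges meeting lost indices is at most $Mm\mu\sqrt{2\beta}=Mm\mu\varphi/8$.
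* The expected number of pairs of distinct edges with the same $\{i,j\}$ is at most $\binom M2\binom{m^2}2(\Delta/n)^2\le Mm\mu\varphi/16$.

So in some outcome, at least $Mm\mu\varphi/4$ pairs of sets $A_i,A_j$ are adjacent. Contracting the sets gives a minor of average degree at least $m\mu\varphi/2\ge\Delta$. This contradiction proves the claim.

*Step 3: colouring.* By the Erdős–Szekeres bound, a $K_r$-free graph on $n\ge1$ vertices has an independent set of size at least $n^{1/(r-1)}/2$. By repeatedly removing such sets, every $K_r$-free graph on at most $N$ vertices can be coloured with
$$O(N^{1-1/r}\lambda)=O(h\varphi\lambda^4)$$
colours. Choose an integer $\kappa=O(h\varphi\lambda^4)$ that is at least this number and at least $2A\varphi\Delta\lambda$.

Let $G'$ be a nonempty induced subgraph of $G$. At least half its vertices have degree at most $\Delta$. Let them induce $H$, with $n$ vertices. Use the claim repeatedly to split $H$ into pieces of at most $N$ vertices. Charging each cut to its smaller side shows that at most $\varphi\Delta n\log n\le\kappa n/2$ edges join different pieces.

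Colour each piece with $\kappa$ colours. Independently in each piece, choose one colour uniformly and keep the vertices of that colour. In expectation, we keep $n/\kappa$ vertices and at most $n/(2\kappa)$ edges. Deleting one end of each edge gives $\alpha(G')\ge|V(G')|/(4\kappa)$.

Repeatedly removing such independent sets gives $\chi(G)=O(\kappa\lambda)=O(h\varphi\lambda^5)$. Since $h^{1/r}\ge2^{\sqrt{C\lambda}}$, this is at most $h^{1-1/(20r)}$ when $C$ is large. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* A graph of treewidth at most $h-1$ has no $K_{h+1}$ minor. So $f_r(h)\ge g(h-1,r)\ge(1-2^{2-r})h$. The last inequality of the theorem holds when $C\ge100$.

For the upper bound, let $G$ be $K_r$-free with $\operatorname{had}(G)\le h$, and apply Theorem 5. By Lemma 11, each block splits into at most
$$p=h^{1-1/(20r)}+7$$
independent classes. These are its thin sets, which we declare thin, and non-thin classes of size at most $h^A$. Put
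$$m=h^{1-1/(80r)},\qquad L=\frac{2h}m,\qquad M=\lceil16L^2\ln(2h^A)\rceil,\qquad q=rM.$$
Then $pq=O(rh^{1-1/(40r)}\log h)$. So, for a sufficiently large absolute constant $C$,
$$3pq\le m,\qquad 11m\le h^{1-1/(100r)}.$$
Define
$$a_i=(1-2^{-i})(h+8m),\qquad k=\lceil a_{r-2}+2m\rceil.$$
We have $2a_i-a_{i-1}=h+8m$ and $k\le(1-2^{2-r})h+11m\le2h$. It suffices to colour $G$ with $k$ colours.

Process the forest from the top down, colouring each block one class at a time. While we work at $x$, let $U$ consist of $N(R_x)$ and the coloured part of $B_x$. This contains all coloured neighbours of the next class. We maintain a certificate on $U$ such that:

* each class contains at most $q$ tokens;
* $\rho_i\le a_i$ for every $i\in[r-2]$.

At a root, $U$ is initially empty. If $y$ is a child of $x$, then $N(R_y)\subseteq N(R_x)\cup B_x$, so we can pass to $y$ by restricting the final certificate at $x$. It remains to add one class $J\subseteq B_x$.

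The block $B_x$ and the two blocks from (D3) together contain at most $3pq\le m$ tokens. The other tokens have no rivals and contain at most $h-1$ vertices in total. So the total weight is at most $h+2m$, and at most $m$ tokens have rivals. Lemma 8 gives an available set of at most $k/m\le L$ colours.

Let $I=\{i\in[r-2]:\rho_i>a_i-q\}$. For $i\in I$, Lemma 9 shows that the number of $i$-critical components is at least
$$2(a_i-q)-a_{i-1}-(h+2m)=6m-2q\ge4m.$$
At most $k/L\le m$ of them have more than $L$ colours. So at least $3m\ge8M$ have at most $L$ colours.

Apply Lemma 10(a) if $J$ is thin, and Lemma 10(b) otherwise. At most $q$ tokens are added. For $i\in I$, the value $\rho_i$ does not increase. For $i\notin I$, it increases by at most $q$, so it remains at most $a_i$. Both invariants are preserved, and all of $G$ is properly coloured. ∎

*Proof of Corollary 2.* (a) We may assume $\omega(G)\ge2$. Put $r=\omega(G)+1$ and $h=\chi(G)$. If $c$ is small enough, then $h\ge2^{Cr^2}$. If $\operatorname{had}(G)\le h$, Theorem 1 gives $\chi(G)<h$, a contradiction. So in fact $\operatorname{had}(G)>\chi(G)$.

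(b) Fix one graph $H$ with $\chi(H)>\operatorname{had}(H)$, as given by [14]. For $n\ge2$, apply [4, Theorem 2] with $t=n-1$ and $r=\lfloor\log n\rfloor+2$. This gives a graph $G_0$ with $\chi(G_0)=n$ and $\omega(G_0)\le\log n+1$, and a tree-decomposition of $G_0$ with bags of size at most $n$.

Every proper colouring of $G_0$ uses $n$ colours on some bag. Otherwise, renaming colours bag by bag down the tree would give an $(n-1)$-colouring.

For each bag, add a new copy of $H$ complete to that bag. The resulting graph $G$ has $\chi(G)\ge n+\chi(H)$. It is a subgraph of a clique-sum of joins $K_j\vee H$ with $j\le n$. Hence
$$\operatorname{had}(G)\le n+\operatorname{had}(H)<\chi(G).$$
Finally, $\omega(G)\le\log n+1+\omega(H)$. ∎

## 6. Link graphs

An *$\ell$-link* of a loopless multigraph $G$ is a walk of length $\ell$ in which consecutive edges differ, identified with its reverse. The graph $\mathbb L_\ell(G)$ has the $\ell$-links as vertices. Each $(\ell+1)$-link gives an edge between its two segments of length $\ell$.

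*Proof of Theorem 4.* The case $\ell=1$ is due to Reed and Seymour [16], and the case of even $\ell$ to Jia and Wood [9, Theorem 1.5(2)]. Let $\ell\ge3$ be odd. Let $d$ be the degeneracy of $G$, and put $N=\max\{6,d\}$. We show that $\chi(\mathbb L_\ell(G))\le N$.

We have $\chi(G)\le N+1\le\binom{N-1}{\lceil N/2\rceil}$. So we can give each vertex $v$ a set $A_v^+\subseteq[N-1]$ of size $\lceil N/2\rceil$, with adjacent vertices receiving different sets. Put $A_v^-=[N]\setminus A_v^+$. For each edge $uv$, all four intersections $A_u^\pm\cap A_v^\pm$ are nonempty.

Each $(\ell-1)$-link $P$ has two distinct directions. Call one positive and the other negative. If $v$ is the middle vertex of $P$, assign $A_v^+$ and $A_v^-$ to these directions respectively.

Each of the two directions of an $\ell$-link begins with a directed $(\ell-1)$-link. The middle vertices of these two segments are adjacent, so their assigned sets intersect. Colour the $\ell$-link by an element of this intersection.

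Suppose two $\ell$-links are joined by an $(\ell+1)$-link with middle segment $P$ of length $\ell-1$. Then, suitably directed, they begin with opposite directions of $P$. Their colours lie in complementary sets, so the colouring is proper.

Hadwiger's conjecture holds for graphs of chromatic number at most six [17]. In the remaining case, $\mathbb L_\ell(G)$ has an edge, so $\operatorname{had}(\mathbb L_\ell(G))\ge d$ by [9, Theorem 1.3]. Since then $\chi(\mathbb L_\ell(G))\le d$, the theorem follows. ∎
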